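\documentclass[12pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Cu}{\mathcal{C}}
\newcommand{\Su}{\mathcal{S}}
\newcommand{\Tot}{\mathcal{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Fu}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tl}{\preccurlyeq}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
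\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dvg}{div}

\title[Metrics of bounded integral curvature]{The scalar curvature
  measure of metrics with bounded integral curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We consider Riemannian metrics, on a closed manifold of any
  dimension, whose curvature tensors are bounded in $L^1$. We show that
  when such metrics converge uniformly, their scalar curvature measures
  converge weakly to a measure determined by the limit. This is a
  higher-dimensional counterpart of Alexandrov's theorem on surfaces of
  bounded integral curvature, and it requires no sign condition. At
  smooth metrics we obtain a sharp Lipschitz estimate, together with
  the lower semicontinuity of convex curvature integrals. The proofs
  rest on a new $L^1$ estimate for the Ricci flow.
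\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Fix a closed manifold $M$ of dimension $n\ge3$. A smooth metric $g$ on
$M$ determines a signed measure $R_g\,dv_g$, where $R_g$ is the scalar
curvature, as well as a \emph{total absolute curvature}
\[
  \Tot(g):=\int_M|\Rm_g|\,dv_g .
\]
Since $R_g$ is quadratic in the first derivatives of $g$, the measure
$R_g\,dv_g$ is not continuous under uniform convergence of metrics. On
surfaces, however, a bound on $\Tot$ is all that is needed for the
curvature measures to converge, and their limit depends only on the
limit metric \cite[Ch.~VII, \S13]{AZ}. This theorem is the basis of
Alexandrov's theory of surfaces of bounded integral curvature (see
\cite{Tr} for a survey).

The results known in higher dimensions each ask for something more.
Geroch and Traschen \cite{GT} define curvature as a distribution, which
is continuous when the metrics converge both uniformly and in $H^1$.
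Cheeger, M\"uller and Schrader \cite{CMS} prove convergence for the
piecewise flat metrics built on uniformly fat triangulations of a fixed
smooth metric. Lebedeva and Petrunin \cite{LP} obtain weak convergence
of the whole curvature tensor along noncollapsing Gromov--Hausdorff
limits, provided that the sectional curvature is bounded below.
Hamanaka \cite{Ha} passes lower bounds on the total scalar curvature to
the limit under further sign and regularity assumptions. For uniform
convergence alone there is Gromov's theorem that pointwise lower bounds
on scalar curvature survive \cite{Gr}, which Bamler \cite{Ba} and
Burkhardt-Guim \cite{BG} approached through the Ricci flow. To our
knowledge, it has been open whether a bound on $\Tot$ suffices when
$n\ge3$, even if the limit is smooth.

We show here that it does. Let $\Cu$ denote the space of algebraic
curvature tensors on $\R^n$.

\begin{theorem*}[Theorems \ref{thm:lip}, \ref{thm:measure} and
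  \ref{thm:lsc}]
  Suppose that smooth metrics $g_i$ converge uniformly to a continuous
  metric $g$, and that $\sup_i\Tot(g_i)<\infty$. Then $R_{g_i}dv_{g_i}$
  converges weakly to a signed Radon measure that depends only on $g$.

  If $g$ is smooth, this measure is $R_g\,dv_g$, and
  \[
    \int_M\Phi(\Rm_g)\,dv_g\le
    \liminf_{i\to\infty}\int_M\Phi(\Rm_{g_i})\,dv_{g_i}
  \]
  for every convex, lower semicontinuous, $O(n)$-invariant function
  $\Phi:\Cu\to[0,\infty]$. Moreover, every smooth metric $h$ that is
  sufficiently $C^0$-close to $g$ satisfies, for all smooth $\varphi$,
  \[
    \Big|\int_M\varphi R_h\,dv_h-\int_M\varphi R_g\,dv_g\Big|
    \le C(g)\,\|\varphi\|_{C^2}\,\|h-g\|_{C^0}\,\big(1+\Tot(h)\big).
  \]
\end{theorem*}

The last estimate is sharp. One cannot replace $\Tot$ by the $L^1$ norm
of the scalar curvature, or by $\int|\Rm|^q$ with $q<1$. Nor can one
replace uniform convergence of the metric tensors by uniform convergence
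of distances, as is possible on surfaces. Examples are given in Section
\ref{sec:examples}. There we also deduce that every closed, convex,
invariant curvature condition containing no line is preserved by uniform
limits, and we point out a conflict with the literature (Remark
\ref{rmk:lohkamp}). We make no claim about weak convergence of the full
curvature tensor in fixed coordinates.

As in \cite{Ba}, we smooth the metrics by the Ricci flow. The resulting
flows satisfy $|\Rm|\le\eps/t$ with $\eps$ small, and the problem is to
control how much curvature they create. The obvious bound,
$\iint|\Rm|^2$, diverges logarithmically for the flow out of a
two-dimensional cone times $\R^{n-2}$. On the other hand, no curvature
is created in that example. We prove that, in general,
\[
  \int_0^T\!\!\int_M|\Rm|\,\dist(\Rm,\Su)\,dv\,dt
  \le C(n)\,\eps\,\Tot(g_0),
\]
where $\Su$ consists of the curvature tensors of products of a surface
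with $\R^{n-2}$ (Theorem \ref{thm:flow}). The proof draws on Hamilton's
matrix Harnack estimate \cite{H3} and on his entropy for surfaces
\cite{H1}. The combination of heat flow monotonicity with a differential
constraint, here the second Bianchi identity, was used by Stolyarov
\cite{St} for linear $L^1$ inequalities.

Section \ref{sec:background} collects the facts that we need about
curvature tensors and the Ricci flow. In Section \ref{sec:weight}, we
introduce a weight that dominates the curvature and use it to prove the
estimate just stated. The convergence theorems follow in Section
\ref{sec:convergence}.

\section{Curvature and the Ricci flow}\label{sec:background}

\subsection{Tensors of surface type}

\begin{convention}
  We identify vectors with covectors and sum over repeated indices in
  orthonormal frames. For $F\in\Cu$, the $F_{ijij}$ are sectional
  curvatures, and $F[S]_{ik}:=F_{ijkl}S_{jl}$ for symmetric $S$. We view
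  $F$ both as a symmetric endomorphism of $\Lambda^2$ and as a $2$-form
  with values in $\Lambda^2$. The operations $v\wedge F$ and $\iota_vF$
  act on the form part. Unless otherwise indicated, $c$ and $C$ are
  positive constants depending only on $n$.
\end{convention}

\begin{definition}
  A tensor is of \emph{surface type} if it equals
  $\sigma\,\omega\otimes\omega$, where $\sigma\in\R$ and $\omega$ is a
  simple unit $2$-form. We write $\Su$ for the cone of these tensors and
  put $N(F):=\dist(F,\Su)$.
\end{definition}

Let $\Pi$ be the orthogonal projection onto the plane of $\omega$, and
let $\Pi':=1-\Pi$. We use the same letters for their images. For
$F=\sigma\,\omega\otimes\omega$ we have
\begin{equation}\label{eq:planar}
  \Ric F=\sigma\Pi,\qquad\scal F=2\sigma,\qquad
  F[S]=\sigma\big(\tr(\Pi S)\Pi-\Pi S\Pi\big).
\end{equation}
Note that a polynomial vanishing on $\Su$ is $O(N)$ on the unit ball of
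$\Cu$.

\begin{lemma}\label{lem:algebra}
  Let $0\ne P\in\Cu$, and let $P_0=\sigma\,\omega\otimes\omega$ be a
  nearest point of $\Su$. Let $\pi$ project the values of a
  $\Lambda^2$-valued form onto $\omega^\perp$. Then $|\sigma|\ge c|P|$,
  and
  \[
    |\iota_vP|\ge|\sigma|\,|\Pi v|\ \text{ for all }v,\qquad
    N(P)\le C\max_{v\in\Pi,\ |v|=1}|v\wedge\pi P| .
  \]
\end{lemma}

\begin{proof}
  The number $\sigma=\ip{P\omega}{\omega}$ is a sectional curvature of
  largest absolute value, so $|\sigma|\ge c|P|$. As the plane is
  critical, $P\omega=\sigma\omega+\alpha$ with $\alpha\in\Lambda^2\Pi'$.
  Hence $|\iota_vP|\ge|\iota_v(P\omega)|\ge|\sigma||\Pi v|$.

  The tensor $B=P-P_0$ satisfies $\pi B=\pi P$ and lies in the linear
  space $\{B\in\Cu: B\omega\in\Lambda^2\Pi'\}$. It suffices to show that
  an element of this space is zero if $v\wedge\pi B=0$ for all
  $v\in\Pi$. In that case each component of $\pi B$ is a multiple of
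  $\omega$. By symmetry, $B=\omega\otimes\alpha+\alpha\otimes\omega$ with
  $\alpha\in\Lambda^2\Pi'$. The first Bianchi identity gives
  $\omega\wedge\alpha=0$, so $\alpha=0$.
\end{proof}

\subsection{Evolution equations}\label{sec:evolution}

Let $g_t$ be a Ricci flow, and write $F=\Rm$. Let $\nabla_t$ be the time
derivative in Uhlenbeck's evolving orthonormal frames, and put
$\square:=\nabla_t-\Delta$. Then $\square F$ is a universal quadratic
expression in $F$. On surfaces $\square R=R^2$, so we may write
\begin{equation}\label{eq:Z}
  \square F=RF+Z(F),\qquad|Z(F)|\le C|F|\,N(F),
\end{equation}
with $Z$ quadratic. We also have $\partial_t\,dv=-R\,dv$ and
$\square\Ric=2F[\Ric]$. For a function $f$ and a tensor $P$, the
commutation rules (cf.~\cite[\S2]{H2}) read
\begin{equation}\label{eq:commute}
  \begin{gathered}
    \square\nabla f=\nabla\square f,\qquad
    \square\nabla^2f=\nabla^2\square f+2F[\nabla^2f],\\
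    \square\nabla_cP=\nabla_c\square P-2F_{ac}\cdot\nabla_aP,
  \end{gathered}
\end{equation}
where $F_{ac}\cdot{}$ is the action of $[\nabla_a,\nabla_c]$ on the
indices of $P$.

\begin{remark}\label{rmk:kato}
  We will twice consider a function $\Psi$ that is the maximum, over a
  compact $O(n)$-invariant set of tensor parameters, of an expression
  that is affine in some smooth tensor fields. Such a function is
  semiconvex. At almost every point we may bound $\square\Psi$ from above
  by holding any maximizing parameter fixed, since its parallel
  extension gives a smooth function touching $\Psi$ from below. The
  singular part of $\Delta\Psi$ is nonnegative, so the resulting
  inequality can be integrated.
\end{remark}

Suppose now that $|F|\le\eps/t$, with $\eps$ small. To obtain local
estimates near $(x,t_0)$, we rescale so that $t_0=1$ and pull the flow
back by the exponential map of $g_1$ at $x$. For $0<\tau\le1/2$, consider
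the cylinders
\[
  Q_\tau:=B(0,1)\times[1-\tau^2,1],\qquad
  Q_\tau':=B(0,\tfrac12)\times[1-\tau^2/2,1].
\]
By Shi's estimates \cite{Sh}, $\square$ is a parabolic operator on
$Q_\tau$ with scalar principal part, whose coefficients are bounded
together with all their derivatives. The Gaussian bounds for its
fundamental solution and the gradient thereof give the interior
estimates
\begin{equation}\label{eq:interior}
  \|\nabla w\|_{L^q(Q'_\tau)}\le
  C_\tau\big(\|w\|_{L^q(Q_\tau)}+\|\square w\|_{L^q(Q_\tau)}\big),
  \qquad q=1,\infty,
\end{equation}
for tensor fields $w$. The same holds for other nested cylinders with a
common top time.

\subsection{The Ricci--DeTurck flow}

The flows to which we will apply our estimate come from the following
result, which goes back to Simon \cite{Si} and Koch--Lamm \cite{KL}.

\begin{theorem}[{\cite[\S3]{BG}}]\label{thm:deturck}
  There is $\delta_0(n)>0$ such that, for each smooth Ricci flow
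  $\bar g_t$ on $M$, the following holds for some $T_0>0$. If $h$ is a
  smooth metric with $\delta:=\|h-\bar g_0\|_{C^0}\le\delta_0$, then the
  Ricci--DeTurck flow $h_t$ with background $\bar g_t$ and $h_0=h$
  exists on $[0,T_0]$, and
  \begin{equation}\label{eq:deturck}
    t^{j/2}|\bar\nabla^j(h_t-\bar g_t)|\le C\delta,\qquad j=0,1,2.
  \end{equation}
  If a sequence of such initial metrics converges uniformly, then their
  flows converge smoothly at each positive time.
\end{theorem}

Here we have made the constants dimensional by rescaling the background
until its geometry is bounded by $1$, which affects only $T_0$. Recall
that $g_t=\chi_t^*h_t$ is a Ricci flow starting at $h$, where the
diffeomorphisms $\chi_t$ are generated by a vector field of size at most
$C|\bar\nabla h_t|\le C\delta/\sqrt t$.

\section{The weight $\ell$}\label{sec:weight}

\subsection{Motivation and definition}

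\begin{convention}
  Throughout this section, $g_t$, $t\in[0,T]$, is a smooth Ricci flow on
  $M$ with $|F|\le\eps/t$, where $\eps$ is smaller than a constant
  $\eps_0(n)$ determined in the course of the proof. We put $b:=1/16$.
\end{convention}

Harnack inequalities apply to positive solutions, and the curvature has
no sign. We therefore write $F=\ell P$, where $\ell$ is a positive
function carrying the mass and $P$ is a bounded tensor carrying the
direction. In view of \eqref{eq:Z}, we would like
$\square\ell=R\ell$. We add a term that lowers $\ell$ where the
curvature has largely cancelled and raises it where $|P|$ threatens to
become large.

Fix a smooth radial function $k:\Cu\to[-1,2]$ such that $k=2$ for
$|P|\le\frac18$, $k\ge0$ for $|P|\le\frac14$, $k=0$ for
$\frac14\le|P|\le\frac12$, $k\le0$ for $|P|\ge\frac12$, and $k=-1$ for
$|P|\ge1$. Then $|k|$ is smooth and nonnegative with bounded Hessian, so
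$|k'|^2\le C|k|$.

\begin{definition}
  Choose a smooth function $\ell_0>|F(\cdot,0)|$ and put
  $m:=\int_M\ell_0\,dv_{g_0}$. Let $\ell$ solve
  \begin{equation}\label{eq:ell}
    \square\ell=\Big(R-\frac\kappa t\Big)\ell,\qquad\ell(\cdot,0)=\ell_0,
  \end{equation}
  where
  \[
    P:=F/\ell,\qquad\theta:=t\ell,\qquad u:=\theta/\eps,\qquad
    \kappa:=u^bk(P).
  \]
  We write $f:=\log\ell$, $r:=\Ric P$, $p:=\scal P$ and $N:=N(P)$.
\end{definition}

It is convenient to use the scale-invariant operators
$D:=\sqrt t\,\nabla$ and $\LL:=t(\square-2\nabla_{\nabla f})$. From
\eqref{eq:Z} and \eqref{eq:ell},
\begin{equation}\label{eq:LP}
  t\,\square u=(1+\theta p-\kappa)u,\qquad\LL P=\theta Z(P)+\kappa P .
\end{equation}

\begin{lemma}
  The function $\ell$ exists and is positive on $[0,T]$, with spatial
  derivatives of all orders continuous up to $t=0$. Furthermore,
  $u\le8$ and $|P|\le1$.
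\end{lemma}

\begin{proof}
  The nonlinear term in \eqref{eq:ell} is the integrable factor
  $t^{b-1}$ times a smooth function of $(x,t,\ell)$ for $\ell>0$. So
  Duhamel's formula gives a short-time solution of the stated
  regularity, which continues as long as $\ell$ and $1/\ell$ are bounded.

  Note that $u|P|\le1$. Where $u=8$ we thus have $\kappa\ge2$ and
  $\square u<0$. Where $|P|=1$ we have $u\le1$ and
  $\LL|P|^2\le C\eps u-2u^b<0$. Both bounds follow from the maximum
  principle. Since $\kappa$ is then bounded, $\ell$ cannot reach zero.
\end{proof}

We measure all quantities by the weighted integrals
\[
  [w]_a:=\int_0^T\!\!\int_Mw\,u^a\,\ell\,dv\,\frac{dt}t .
\]
By \eqref{eq:ell}, a function $w$ satisfies
\begin{equation}\label{eq:balance}
  \int_Mw\,\ell\,dv\,\Big|_{t=0}^{t=T}=[\LL w-\kappa w]_0 .
\end{equation}
The derivatives that we must control are
\[
  \eta:=Df,\qquad H:=D^2f,\qquad\xi:=DP,\qquad\zeta:=D^2P,\qquad
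  \Sigma:=H+\theta r+\tfrac12g .
\]
Here $\zeta_{ac}=D_aD_cP$. Matrices such as $\Sigma$ and $\Pi$ act on the
derivative index of $\xi$. The tensor $\Sigma$ is a Harnack expression.
On the product of an expanding two-dimensional soliton with $\R^{n-2}$,
and with $\ell$ a multiple of $|R|$, it equals $\frac12\Pi'$.

\subsection{Pointwise results on $\ell$}

The derivatives just defined need not be bounded, but they grow more
slowly than any power of $1/u$.

\begin{definition}
  We write $w\tl w'$ if, for every $\gamma>0$, we have
  $|w|\le C(n,\gamma)\,u^{-\gamma}w'$.
\end{definition}

Since $u\le8$, this implies $[|w|]_a\le C(n,a,a')[w']_{a'}$ whenever
$a>a'$.

\begin{lemma}\label{lem:tempered}
  For each $\gamma\in(0,1)$ there are $\tau$ and $C_\gamma$, depending
  only on $n$ and $\gamma$, such that
  $\sup u\le C_\gamma(\inf u)^{1-\gamma}$ on every cylinder $Q_\tau$.
  Moreover, $\eta$, $H$, $\Sigma$, $\xi$ and $\zeta$ are all $\tl1$.
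\end{lemma}

\begin{proof}
  Rescale so that $t_0=1$. Let $\square w=0$, with $w=u$ at $t=1/4$. By
  \eqref{eq:LP}, $w$ and $u$ agree up to a bounded factor on $[1/4,1]$.
  Also $0<w\le8$. Zhang's gradient estimate \cite{Zh} states that
  \[
    (t-\tfrac14)|\nabla\log w|^2\le\log(8/w).
  \]
  So $\psi:=(1+\log(8/w))^{1/2}$ satisfies $|\nabla\psi|\le1$ on
  $[1/2,1]$, and
  $|\square\psi|=|\psi^{-1}-2\psi|\,|\nabla\psi|^2\le2\psi$.

  For $1/2\le s\le t\le1$, the function $\psi(\cdot,t)$ therefore agrees
  up to a factor $e^{\pm2(t-s)}$ with the solution $\tilde\psi$ of
  $\square\tilde\psi=0$ that starts from $\psi(\cdot,s)$. By
  \eqref{eq:commute},
  $(t-s)|\nabla^2\tilde\psi|^2+|\nabla\tilde\psi|^2$ is a subsolution.
  Thus $|\partial_t\tilde\psi|\le C(t-s)^{-1/2}$ and
  $|\tilde\psi(\cdot,t)-\psi(\cdot,s)|\le C$. It follows that
  $\inf\psi\ge e^{-2\tau^2}\sup\psi-C$ on $Q_\tau$. Squaring, with
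  $\tau$ small, gives the first claim.

  Let $u_0$ be the value of $u$ at the top center of $Q_\tau$. The tensor
  $F/\eps$ is bounded by $2u$, and \eqref{eq:Z} is a linear system for it
  with smoothly bounded coefficients. Hence its first two derivatives are
  $O(u_0^{1-\gamma})$ on a smaller cylinder. So is $\nabla u$, by
  \eqref{eq:LP} and \eqref{eq:interior}. As $\gamma$ is arbitrary,
  $\eta,\xi\tl1$. Then $\square\nabla u=\nabla\square u\tl u$ by
  \eqref{eq:LP}, and a second application of \eqref{eq:interior} gives
  $\nabla^2u\tl u$. The remaining bounds follow.
\end{proof}

\begin{lemma}\label{lem:evolution}
  We have
  \[
    \LL\xi=2\Sigma\xi-\tfrac12\xi+\theta A+D(\kappa P),\qquad
    \LL\Sigma=2\Sigma^2-\Sigma+\theta B-D^2\kappa,
  \]
  where
  \[
    A_c=Z'(P)\xi_c+\eta_cZ(P)-2r_{ca}\xi_a-2P_{ac}\cdot(\xi_a+\eta_aP)
  \]
  and $B=B_1+B_2+B_3+B_4$, with
  \begin{align*}
    B_1&=p\Sigma-2(\Sigma r+r\Sigma)+2P[\Sigma],\\
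    B_2&=\theta(2r^2-pr)+r-\tfrac12pg,\\
    B_3&=p\,\eta\otimes\eta+2P[\eta\otimes\eta]-2|\eta|^2r,\\
    B_4&=\eta\otimes Dp+Dp\otimes\eta-2D_\eta r+D^2p .
  \end{align*}
\end{lemma}

\begin{proof}
  By \eqref{eq:commute} and the Ricci identity,
  \[
    \LL\xi_c=\tfrac12\xi_c+D_c(\LL P)+2H_{ca}\xi_a
    -2\theta P_{ac}\cdot(\xi_a+\eta_aP).
  \]
  Next, differentiate $\square f=|\nabla f|^2+R-\kappa/t$ twice, using
  \[
    \nabla^2|\nabla f|^2=2(\nabla^2f)^2+2\nabla_{\nabla f}\nabla^2f
    +2F[\nabla f\otimes\nabla f].
  \]
  Together with \eqref{eq:commute} and the equation for
  $\theta r=t\Ric$, this gives
  \[
    \LL\Sigma=H+\theta r+2H^2+2\theta P[\eta\otimes\eta+H+\theta r]
    +D^2(\theta p)-2D_\eta(\theta r)-D^2\kappa .
  \]
  Now substitute \eqref{eq:LP}, $D\theta=\theta\eta$,
  $D^2\theta=\theta(H+\eta\otimes\eta)$ and
  $H=\Sigma-\theta r-\frac12g$.
\end{proof}

The polynomials $Z(P)$ and $P_{ac}\cdot P$ vanish on $\Su$, so
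$A\tl|\xi|+N$. Since $|k'|^2\le C|k|$, we also have
\begin{equation}\label{eq:Dkappa}
  |D(\kappa P)|\le C\big(|\kappa|(1+|\eta|^2)+|\xi|^2\big).
\end{equation}

\subsection{The multiplier $\lambda$ and the Bianchi identity}

The evolution of $|P|^2$ will give an $L^2$ bound on $\xi$, whereas we
need $L^1$ bounds. The next definition is what allows us to pass from one
to the other.

\begin{definition}
  With $V$ ranging over tensors of the same type as $\xi$, put
  \[
    \Psi:=\max_{|V|\le1}\big(2\ip\xi V-\ip{\Sigma V}V\big)\ge0 .
  \]
\end{definition}

By the optimality conditions for a quadratic function on a ball
\cite{MS}, each maximizer $V$ has a multiplier $\lambda\ge0$ with
\begin{equation}\label{eq:kkt}
  (\Sigma+\lambda)V=\xi,\qquad\Sigma+\lambda\ge0,\qquad
  \lambda(1-|V|)=0 .
\end{equation}
The multiplier is unique. Indeed, if $(V',\lambda')$ were another solution
with $\lambda'>\lambda$, then
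$V'=(\Sigma+\lambda')^{-1}(\Sigma+\lambda)V$ would have norm less than
$1$. Hence $\lambda$ is a continuous function. Note that
\begin{equation}\label{eq:lambda}
  \lambda=\ip\xi V-\ip{\Sigma V}V\tl1,\qquad\Psi\le|\xi|+\lambda .
\end{equation}

Let $W$ be $P$ multiplied by a smooth positive radial function of $P$,
chosen so that $|W|=1$ when $|P|\ge\frac18$. We define
\begin{gather*}
  E_{ac}:=\ip{\iota_aW}{\iota_cW},\qquad
  \beta:=\ip E{\Sigma+\lambda}\ge0,\qquad
  X:=\iota_cP\otimes\xi_c,\qquad Y:=DX,\\
  G:=|\xi|^2+|\zeta|^2+|k(P)|+\lambda+\beta .
\end{gather*}
The next lemma says that all of our error terms are controlled by $G$ and
$Y$.

\begin{lemma}\label{lem:pointwise}
  For every maximizer $V$,
  \[
    N+|\ip AV|+|\ip{BV}V|\tl G+|Y|,\qquad|X|+|\LL X|\tl G+\theta|Y| .
  \]
\end{lemma}

\begin{proof}
  By the product rule,
  \begin{equation}\label{eq:LX}
    \LL X=\iota_c(\LL P)\otimes\xi_c+\iota_cP\otimes(\LL\xi)_c
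    -2\iota_c\xi_a\otimes\zeta_{ac}.
  \end{equation}
  So all the quantities to be estimated are $\tl1$. Where $|P|<\frac18$
  we have $G\ge2$, and there is nothing to prove. We assume from now on
  that $|P|\ge\frac18$, and we use the notation of Lemma
  \ref{lem:algebra}.

  That lemma gives $E\ge c\Pi$, so
  $\tr(\Pi(\Sigma+\lambda))\le C\beta$. As $\Sigma+\lambda$ is
  nonnegative and $\tl1$, it follows that
  \begin{equation}\label{eq:sigmapi}
    |\Pi\Sigma\Pi|+|\Sigma\Pi|^2\tl G .
  \end{equation}

  The second Bianchi identity for $F=\ell P$ reads
  \begin{equation}\label{eq:bianchi1}
    \eta\wedge P+e_a\wedge\xi_a=0 .
  \end{equation}
  Differentiating it in a direction $v$ and substituting for $H$, we get
  \begin{equation}\label{eq:bianchi2}
    \tfrac12v\wedge P=(\Sigma v)\wedge P-\theta(rv)\wedge P
    +\eta\wedge\xi_v+e_a\wedge\zeta_{va}.
  \end{equation}
  Observe that $(rv)\wedge P$ and
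  $\zeta_{ac}-\zeta_{ca}=\theta P_{ac}\cdot P$ vanish when $P\in\Su$.
  Write $\zeta\Pi$ for $\zeta$ with its second index projected to $\Pi$.
  Take $v\in\Pi$ in \eqref{eq:bianchi2} and apply $\pi$. Since
  $|\pi P|\le N$, Lemma \ref{lem:algebra} yields
  \[
    N\le C\big(|\Sigma\Pi|N+\theta N+|\eta||\Pi\xi|+|\zeta\Pi|\big).
  \]
  The term $C\theta N$ can be absorbed, as $\theta\le8\eps$. Recall that
  $N\le1$. Squaring the inequality gives the first estimate below, and
  using $C|\Sigma\Pi|N\le N/4+C^2|\Sigma\Pi|^2$ gives the second:
  \begin{equation}\label{eq:N}
    N^2\tl G,\qquad N\tl G+|\Pi\xi|+|\zeta\Pi| .
  \end{equation}

  For any vector $v$ we have
  $|\sigma||\Pi'v|=|v\wedge P_0|\le|v\wedge P|+C|v|N$. We apply this to
  $v=\eta$, using \eqref{eq:bianchi1}. We also apply it to each vector
  component $v$ of $V$. For these, $\Sigma v+\lambda v$ is a component of
  $\xi$, so \eqref{eq:bianchi2} shows that
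  $(\frac12+\lambda)\,v\wedge P\tl|\xi|+|\zeta|+N$. Thus
  \begin{equation}\label{eq:tangential}
    |\Pi'\eta|^2+|\Pi'V|^2\tl G .
  \end{equation}
  By \eqref{eq:kkt},
  $\Pi\xi=\Pi(\Sigma+\lambda)\Pi V+\Pi\Sigma\,\Pi'V$. Hence
  \eqref{eq:sigmapi} and \eqref{eq:tangential} give $\Pi\xi\tl G$, and
  then $|X|\le C(|\Pi\xi|+N|\xi|)\tl G$. Next,
  $Y_a=\iota_cP\otimes\zeta_{ac}+O(|\xi|^2)$, so Lemma \ref{lem:algebra}
  gives $|\zeta\Pi|\le C(|Y|+|\xi|^2)$. With \eqref{eq:N}, we have shown
  \begin{equation}\label{eq:linear}
    |\Pi\xi|+|X|\tl G,\qquad N+|\zeta\Pi|\tl G+|Y| .
  \end{equation}

  The terms $r_{ca}\xi_a$ and $P_{ac}\cdot\xi_a$ are contractions of $X$.
  Therefore
  \begin{equation}\label{eq:A}
    A-Z'(P)\xi\tl|X|+N .
  \end{equation}
  Also $|\ip{Z'(P)\xi}V|\le C(|\Pi\xi|+|\xi||\Pi'V|)\tl G$. This proves
  the bound on $\ip AV$.

  In $B_1$, $B_2$ and $B_3$ we may replace $P$ by $P_0$, at a cost
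  $\tl N$, and then use \eqref{eq:planar}. We obtain
  \[
    \ip{B_1V}V=2\sigma\ip{\Sigma V}V-4\sigma\ip{\Sigma V}{\Pi V}
    +O(|\Pi\Sigma\Pi|).
  \]
  This is $\tl G$, because $\Sigma V=\xi-\lambda V$. Further,
  $B_2=-\sigma\Pi'$ and
  \[
    B_3(v,v)=2\sigma\big(\ip{\Pi'\eta}{\Pi'v}\ip{\eta+\Pi\eta}v
    -|\Pi'\eta|^2|\Pi v|^2\big),
  \]
  so both contribute $\tl G$ by \eqref{eq:tangential}. Splitting $\eta$
  and $V$ according to $\Pi$ and $\Pi'$, we find
  \[
    \ip{B_4V}V\tl|\Pi\xi|+|\zeta\Pi|
    +(|\xi|+|\zeta|)(|\Pi'\eta|+|\Pi'V|)\tl G+|Y| .
  \]

  It remains to estimate \eqref{eq:LX}. Its first term is
  $\tl N|\xi|+|X|\tl G$, and its last term is $\tl G$. In the middle
  term we insert Lemma \ref{lem:evolution}. We have
  $\iota_cP\otimes(\Sigma\xi)_c\tl(|\Sigma\Pi|+N)|\xi|\tl G$. The terms
  $\xi$ and $Z'(P)\xi$ contribute $O(|X|)$. By \eqref{eq:A} and
  \eqref{eq:linear}, the rest of $\theta A$ contributes
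  $\tl G+\theta|Y|$. Finally, $D(\kappa P)\tl G$ by \eqref{eq:Dkappa}.
\end{proof}

\subsection{The $L^1$ estimate}

We now put
\[
  I:=[G+|Y|]_{1/2},\qquad J:=m+\eps I .
\]
These are finite, since $G+|Y|$ is bounded and $u=O(t)$. Our goal is to
show that $I\le CJ$, which we do one term at a time. We will repeatedly
use that $\theta=\eps u$, so that
\begin{equation}\label{eq:gain}
  w\tl G+|Y|\quad\text{implies}\quad[\theta|w|]_0\le C\eps I .
\end{equation}

\begin{proposition}\label{prop:energy}
  We have
  $\sup_t\int_M\ell\,dv+[|\xi|^2+|\kappa|]_0+[|\zeta|^2]_b\le CJ$.
\end{proposition}

\begin{proof}
  For $w=|P|^2+\frac18$, equation \eqref{eq:LP} gives
  \[
    \LL w-\kappa w=-2|\xi|^2+2\theta\ip{Z(P)}P+\kappa(|P|^2-\tfrac18)
    \le-2|\xi|^2-\tfrac1{16}|\kappa|+C\theta N .
  \]
  Applying \eqref{eq:balance} on each interval $[0,t]$ and using
  \eqref{eq:gain}, we obtain the first two bounds.

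  For the third, note that
  \begin{equation}\label{eq:ua}
    \LL u^a=a\,u^a\big(1+\theta p-\kappa-(1+a)|\eta|^2\big).
  \end{equation}
  For $w=u^b|\xi|^2$, Lemma \ref{lem:evolution} and \eqref{eq:Dkappa}
  therefore give
  \[
    \LL w-\kappa w\le u^b\big(-2|\zeta|^2+C|\eta||\xi||\zeta|+e\big),
    \qquad e\tl|\xi|^2+|\kappa|+\theta N .
  \]
  The right-hand side is at most
  $-u^b|\zeta|^2+C(|\xi|^2+|\kappa|+\theta N)$. Since $w\ge0$ vanishes at
  $t=0$, we conclude by \eqref{eq:balance}.
\end{proof}

\begin{proposition}\label{prop:lambda}
  We have $[\lambda]_0\le CJ$.
\end{proposition}

\begin{proof}
  By Remark \ref{rmk:kato}, almost everywhere
  $\LL\Psi\le2\ip{\LL\xi}V-\ip{(\LL\Sigma)V}V$. By \eqref{eq:lambda}, the
  leading terms in Lemma \ref{lem:evolution} contribute
  \[
    4\ip\xi{\Sigma V}-2|\Sigma V|^2-\ip\xi V+\ip{\Sigma V}V
    \le2|\xi|^2-\lambda .
  \]
  The terms $\theta A$ and $\theta B$ are handled by Lemma
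  \ref{lem:pointwise} and \eqref{eq:gain}, and $D(\kappa P)$ by
  \eqref{eq:Dkappa}. Next,
  \[
    D^2\kappa=u^b\big(k(bH+b^2\eta\otimes\eta)
    +b(\eta\otimes Dk+Dk\otimes\eta)+k'(\zeta)+k''(\xi,\xi)\big).
  \]
  We have $|\ip{HV}V|\le C+|\xi|+\lambda$ by \eqref{eq:lambda}, and
  $|k'|^2\le C|k|$. Hence
  \[
    |\ip{(D^2\kappa)V}V|+|\kappa|\Psi\le
    C\big(|\kappa|(1+|\eta|^2+\lambda)+|\xi|^2+u^b|\zeta|^2\big).
  \]
  For small $t$ we have $\lambda=0$ and $\Psi=O(t)$. So
  \eqref{eq:balance} and Proposition \ref{prop:energy} give
  \begin{equation}\label{eq:lambda1}
    [\lambda]_0\le CJ+C\big[|\kappa||\eta|^2+|\kappa|\lambda\big]_0 .
  \end{equation}

  Since $D(\ell u^b)=(1+b)\ell u^b\eta$, an integration by parts at each
  time shows that
  \[
    (1+b)\int_M|k||\eta|^2u^b\ell\,dv
    =-\int_M\big(|k|\tr H+\ip\eta{D|k|}\big)u^b\ell\,dv .
  \]
  Here $-\tr H\le C(1+\lambda)$ by \eqref{eq:kkt}, and
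  $|\ip\eta{D|k|}|\le\frac12|k||\eta|^2+C|\xi|^2$. Thus
  $[|\kappa||\eta|^2]_0\le CJ+C[|\kappa|\lambda]_0$. Finally,
  $C|\kappa|\lambda\le\lambda/2+C^2\kappa^2\lambda$, and
  $|\kappa|\lambda$ is bounded because $\lambda\tl1$. Inserting these
  bounds into \eqref{eq:lambda1} proves the claim.
\end{proof}

\begin{proposition}\label{prop:beta}
  We have $[\beta]_{1/8}\le CJ$.
\end{proposition}

\begin{proof}
  Put $a=1/8$. By \eqref{eq:balance}, \eqref{eq:ua} and Proposition
  \ref{prop:energy},
  \begin{equation}\label{eq:monotone}
    \big[1+\theta p-(1+a)|\eta|^2\big]_a\le CJ .
  \end{equation}
  Let $\rho:=\ell u^a$, so that $D\rho=(1+a)\rho\eta$. We write
  $w\equiv w'$ if, at each time, $\int_M(w-w')\rho\,dv=\int_Me\rho\,dv$
  with $e\tl|\xi|^2+|k|+\theta N$. As $a>b$, this implies
  $|[w-w']_a|\le CJ$. We claim that the integrand in \eqref{eq:monotone}
  is $\equiv\ip E\Sigma$. The proposition will follow, since
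  $\beta\le\ip E\Sigma+C\lambda$.

  Write $dW=e_c\wedge D_cW$ and $\dvg W=\iota_cD_cW$. By
  \eqref{eq:bianchi1}, $|DW|+|\eta\wedge W|\le C|\xi|$. Also, $|W|^2-1$
  and $D|W|^2$ are $\tl|k|$. From
  $|\eta|^2|W|^2=|\iota_\eta W|^2+|\eta\wedge W|^2$ and an integration by
  parts,
  \[
    (1+a)|\eta|^2\equiv(1+a)E(\eta,\eta)\equiv-\ip EH-(\dvg E)(\eta).
  \]
  A direct computation gives
  \[
    (\dvg E)(\eta)=\ip{\dvg W}{\iota_\eta W}+\tfrac12D_\eta|W|^2
    -\ip{\eta\wedge W}{dW}\equiv\ip{\dvg W}{\iota_\eta W}.
  \]
  The curvature term in the Weitzenb\"ock formula for the
  $\Lambda^2$-valued form $W$ is a bounded multiple of $\theta$ times a
  quadratic polynomial in $P$. This polynomial vanishes on $\Su$, since
  the product of a surface of constant curvature with $\R^{n-2}$ has
  parallel curvature. The term is therefore $O(\theta N)$, and
  \begin{align*}
    (1+a)\ip{\dvg W}{\iota_\eta W}
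    &\equiv\rho^{-1}\ip{\dvg W}{\dvg(\rho W)}\\
    &\equiv\rho^{-1}\big(\ip{DW}{D(\rho W)}-\ip{dW}{d(\rho W)}\big)\\
    &=|DW|^2-|dW|^2
      +(1+a)\big(\tfrac12D_\eta|W|^2-\ip{dW}{\eta\wedge W}\big)
      \equiv0 .
  \end{align*}
  So the integrand in \eqref{eq:monotone} is
  $\equiv1+\theta p+\ip EH$. Where $|P|\ge\frac18$ we have $\tr E=2$, and
  $\ip Er-p=O(N)$ by \eqref{eq:planar}. Hence
  $1+\theta p+\ip EH\equiv\ip E\Sigma$, as claimed.
\end{proof}

\begin{proposition}\label{prop:Y}
  We have $[|Y|]_{1/2}\le CJ$.
\end{proposition}

\begin{proof}
  The tensor $\ell X$ satisfies
  $t\,\square(\ell X)=\ell(\LL X+(\theta p-\kappa)X)$. By Lemma
  \ref{lem:tempered}, we can fix $\tau$ so that
  $\sup u^{1/2}\le C\inf u^{1/4}$ on every $Q_\tau$. Then
  \eqref{eq:interior}, with $q=1$, gives
  \[
    \int_{Q'_\tau}u^{1/2}|D(\ell X)|\le
    C\int_{Q_\tau}u^{1/4}\ell\,(|X|+|\LL X|).
  \]
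  Integrate this over the center $x\in M$. The geodesic flow preserves
  the Liouville measure, so
  $\int_M\int_{|v|<s}w(\exp_xv)\,dv\,dx=|B(0,s)|\int_Mw$ for any $w$ and
  $s$. Now undo the rescaling and sum over the top times
  $t_0=T(1-\tau^2/2)^j$, $j\ge0$. The time intervals of the $Q'_\tau$
  cover $(0,T]$, and those of the $Q_\tau$ have bounded overlap. Since
  $\ell Y=D(\ell X)-\ell\,\eta\otimes X$, we obtain
  \[
    [|Y|]_{1/2}\le C\big[|X|+|\LL X|\big]_{1/4}
    \le C\big[G+\theta|Y|\big]_{1/8},
  \]
  where the second step is Lemma \ref{lem:pointwise}. The three preceding
  propositions give $[G]_{1/8}\le CJ$. (Recall that
  $[|k|]_b=[|\kappa|]_0$.) The remaining term is at most $C\eps I$, by
  \eqref{eq:gain}.
\end{proof}

Together, these propositions give the estimate announced in the
introduction.

\begin{theorem}\label{thm:flow}
  There is $\eps_0(n)>0$ with the following property. If $g_t$,
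  $t\in[0,T]$, is a smooth Ricci flow on a closed manifold with
  $|\Rm|\le\eps/t$, where $\eps\le\eps_0$, then
  \[
    \sup_t\Tot(g_t)\le C\,\Tot(g_0),\qquad
    \int_0^T\!\!\int_M|\Rm|\,N(\Rm)\,dv\,dt\le C\eps\,\Tot(g_0).
  \]
\end{theorem}

\begin{proof}
  Propositions \ref{prop:energy}--\ref{prop:Y} show that
  $I\le C(m+\eps I)$, with $C$ independent of $\eps$. For $\eps_0$ small,
  we get $I\le Cm$ and $J\le Cm$. Since $|F|\le\ell$, Proposition
  \ref{prop:energy} gives $\Tot(g_t)\le Cm$. By \eqref{eq:gain},
  \[
    \int_0^T\!\!\int_M|F|\,N(F)\,dv\,dt\le[\theta N]_0\le C\eps m .
  \]
  Finally, $m$ can be taken arbitrarily close to $\Tot(g_0)$.
\end{proof}

\section{Convergence results}\label{sec:convergence}

\subsection{Comparison with the flow}

For a function $\varphi$ on $M$ and an $O(n)$-invariant function $\Phi$
on $\Cu$, write
\[
  \Fu_{\Phi,\varphi}(h):=\int_M\varphi\,\Phi(\Rm_h)\,dv_h,\qquad
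  \mathcal R_\varphi(h):=\int_M\varphi R_h\,dv_h .
\]
We call $\Phi$ \emph{elementary} if it is the maximum of a compact,
$O(n)$-invariant family of affine functions. For instance, $\scal$ and
$-\scal$ are elementary.

\begin{lemma}\label{lem:compare}
  In the setting of Theorem \ref{thm:deturck}, there are
  $\delta_1(n)>0$ and constants $T_1,\bar C>0$, depending on $\bar g_t$,
  such that the following holds for $\delta\le\delta_1$ and $T\le T_1$.
  If $\Phi$ is elementary and $\varphi\ge0$ is smooth, then
  \[
    \Fu_{\Phi,\varphi}(h_T)\le\Fu_{\Phi,\varphi}(h)
    +C(n,\Phi)\big(1+\Tot(h)\big)\,e,
  \]
  where
  $e:=\delta\|\varphi\|_{C^0}+\bar C(T+\delta\sqrt T)\|\varphi\|_{C^2}$.
  Moreover, for every smooth $\varphi$,
  \begin{equation}\label{eq:compare}
    |\mathcal R_\varphi(h_T)-\mathcal R_\varphi(h)|
    \le C\big(1+\Tot(h)\big)\,e .
  \end{equation}
\end{lemma}

\begin{proof}
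  We allow $\bar C$ to increase from line to line. By
  \eqref{eq:deturck}, the Ricci flow $g_t=\chi_t^*h_t$ satisfies
  $|F|\le\eps/t$ on $(0,T]$, with $\eps=C\delta+\bar CT$. So Theorem
  \ref{thm:flow} applies when $\delta_1$ and $T_1$ are small.

  Let $\varphi_t$ solve $(\partial_t+\Delta_{g_t})\varphi_t=0$ with
  $\varphi_T=\varphi\circ\chi_T$. Then
  $0\le\varphi_t\le\|\varphi\|_{C^0}$. By \eqref{eq:deturck},
  \[
    |(\partial_t+\Delta_{g_t})(\varphi\circ\chi_t)|
    \le\bar C(1+\delta/\sqrt t)\|\varphi\|_{C^2},
  \]
  so the maximum principle gives
  $|\varphi_0-\varphi|\le\bar C(T+\delta\sqrt T)\|\varphi\|_{C^2}$.

  Suppose that $\Phi(F)=\ip SF+s$ at a given point, for an affine function
  of the family. By Remark \ref{rmk:kato} and \eqref{eq:Z},
  $\square\Phi(F)-R\,\Phi(F)\le\ip S{Z(F)}-sR$. Hence
  \[
    \frac d{dt}\int_M\varphi_t\,\Phi(F)\,dv\le
    C(n,\Phi)\,\|\varphi\|_{C^0}\int_M\big(|F|\,N(F)+|F|\big)\,dv .
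  \]
  By Theorem \ref{thm:flow}, the time integral of the right-hand side is
  at most $C(n,\Phi)\|\varphi\|_{C^0}(\eps+T)\Tot(h)$. Replacing
  $\varphi_0$ by $\varphi$, and using $|\Phi(F)|\le C(n,\Phi)(1+|F|)$, we
  obtain the first claim. For the second, take $\Phi=\pm\scal$ and write
  $\varphi$ as the difference of $\varphi+\|\varphi\|_{C^0}$ and a
  constant.
\end{proof}

\subsection{The scalar curvature measure}

We treat smooth limits first, where we can choose $T$ explicitly.

\begin{theorem}\label{thm:lip}
  For each smooth metric $g$ there are $\delta(g),C(g)>0$ such that every
  smooth metric $h$ with $\|h-g\|_{C^0}\le\delta(g)$ satisfies
  \[
    |\mathcal R_\varphi(h)-\mathcal R_\varphi(g)|\le
    C(g)\,\|\varphi\|_{C^2}\,\|h-g\|_{C^0}\,\big(1+\Tot(h)\big)
  \]
  for all smooth $\varphi$.
\end{theorem}

\begin{proof}
  Let $\bar g_t$ be the Ricci flow of $g$, and take
  $T=\delta=\|h-g\|_{C^0}$. Put $w=h_T-\bar g_T$. The difference between
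  the scalar curvature densities of $h_T$ and $\bar g_T$ is a linear
  second-order expression in $w$, plus a remainder bounded by
  $C(g)(|w||\bar\nabla^2w|+|\bar\nabla w|^2+|w|^2)$. Integrating the
  linear part by parts and using \eqref{eq:deturck}, we get
  \[
    |\mathcal R_\varphi(h_T)-\mathcal R_\varphi(\bar g_T)|
    \le C(g)\|\varphi\|_{C^2}(\delta+\delta^2/T).
  \]
  Also
  $|\mathcal R_\varphi(\bar g_T)-\mathcal R_\varphi(g)|\le
  C(g)\|\varphi\|_{C^0}T$. Adding \eqref{eq:compare} gives the result.
\end{proof}

\begin{theorem}\label{thm:measure}
  Let smooth metrics $g_i$ converge uniformly to a continuous metric $g$,
  with $\Tot(g_i)\le\Lambda$. Then $R_{g_i}dv_{g_i}$ converges weakly to
  a signed Radon measure depending only on $g$. If $g$ is smooth, this
  measure is $R_g\,dv_g$.
\end{theorem}

\begin{proof}
  The measures have bounded total variation, so for convergence it
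  suffices to show that $\mathcal R_\varphi(g_i)$ is a Cauchy sequence
  for each smooth $\varphi$. Given $\delta<\delta_1$, choose a smooth
  $\bar g_0$ with $\|g-\bar g_0\|_{C^0}<\delta$. Then choose $T\le T_1$
  so small that $\bar C(T+\delta\sqrt T)\|\varphi\|_{C^2}\le\delta$. For
  large $i$, the Ricci--DeTurck flows $g_{i,t}$ are defined, and
  \eqref{eq:compare} gives
  \[
    |\mathcal R_\varphi(g_i)-\mathcal R_\varphi(g_{i,T})|
    \le C(1+\Lambda)(1+\|\varphi\|_{C^0})\,\delta .
  \]
  By Theorem \ref{thm:deturck}, $\mathcal R_\varphi(g_{i,T})$ converges.
  Since $C$ depends only on $n$ and $\delta$ is arbitrary,
  $\mathcal R_\varphi(g_i)$ is Cauchy.

  Two sequences converging to $g$ can be interlaced, so they have the same
  limit measure. If $g$ is smooth, one of them may be taken constant.
\end{proof}

\begin{theorem}\label{thm:lsc}
  In the situation of Theorem \ref{thm:measure}, suppose that $g$ is
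  smooth. Let $\Phi:\Cu\to[0,\infty]$ be convex, lower semicontinuous and
  $O(n)$-invariant, and let $\varphi\ge0$ be smooth. Then
  \[
    \Fu_{\Phi,\varphi}(g)\le\liminf_{i\to\infty}\Fu_{\Phi,\varphi}(g_i).
  \]
\end{theorem}

\begin{proof}
  The function $\Phi$ is the supremum of countably many affine functions.
  Taking the maximum of $0$ and the orbits of finitely many of these, we
  write $\Phi$ as an increasing limit of nonnegative elementary functions.
  By monotone convergence, we may assume that $\Phi$ is elementary.

  Let $\bar g_t$ be the Ricci flow of $g$. For fixed $T$, the metrics
  $g_{i,T}$ converge to $\bar g_T$ in $C^2$ by \eqref{eq:deturck}. Lemma
  \ref{lem:compare} then gives
  \[
    \Fu_{\Phi,\varphi}(\bar g_T)\le\liminf_i\Fu_{\Phi,\varphi}(g_i)
    +C(g,\Phi,\varphi,\Lambda)\,T .
  \]
  Now let $T\to0$.
\end{proof}

In particular, $\int|\Rm|^q\,dv$ is lower semicontinuous in the uniform
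topology on smooth metrics for every $q\ge1$. No further hypothesis is
needed here, since a bound on this integral implies a bound on $\Tot$.

\subsection{Closed curvature conditions and examples}\label{sec:examples}

Under a pointwise curvature condition, Theorem \ref{thm:lip} often
supplies the bound on $\Tot$ by itself.

\begin{corollary}\label{cor:closed}
  Let $K\subset\Cu$ be closed, convex and $O(n)$-invariant, and suppose
  that $K$ contains no line. If smooth metrics $g_i$ with $\Rm_{g_i}\in K$
  converge uniformly to a smooth metric $g$, then $\Tot(g_i)$ is bounded
  and $\Rm_g\in K$.
\end{corollary}

\begin{proof}
  The recession cone $K_\infty$ of $K$ is invariant and contains no line.
  So the $O(n)$-average of a nonzero $F\in K_\infty$ is a nonzero element
  of $K_\infty$. This average is the constant curvature tensor with the
  same scalar curvature as $F$. Hence, for one choice of sign,
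  $\pm\scal>0$ on $K_\infty\setminus\{0\}$. By compactness,
  $|F|\le\pm C_1\scal F+C_2$ on $K$, with constants depending on $K$.
  Theorem \ref{thm:lip}, with $\varphi=1$, now gives
  \[
    \Tot(g_i)\le C(g,K)\big(1+\|g_i-g\|_{C^0}\,\Tot(g_i)\big).
  \]
  Thus $\Tot(g_i)$ is bounded, and we apply Theorem \ref{thm:lsc} to
  $\Phi=\dist(\cdot,K)$.
\end{proof}

For sets $K$ on which the sectional curvature is bounded below, this is
contained in \cite{LP}. For nonnegative isotropic curvature, which is
preserved by the Ricci flow, see \cite{Ri}. The corollary also covers,
for example, the pinching conditions $|\Rm|\le\Lambda R$ and
$|\Rm|\le-\Lambda R$, for every $\Lambda$.

\begin{remark}\label{rmk:lohkamp}
  Lohkamp \cite{Lo} proved that metrics of negative scalar curvature are
  $C^0$-dense. His theorem is also commonly quoted for negative Ricci
  curvature. When $n=3$, the set $\{\Ric\le0\}$ contains no line, so the
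  Ricci version is incompatible with Corollary \ref{cor:closed}. We have
  not traced this discrepancy to a particular step of \cite{Lo}, and no
  result of that paper is used above. There is no conflict with the
  statement for scalar curvature, or with the existence of metrics of
  negative Ricci curvature.
\end{remark}

We finish by showing that the hypotheses of Theorems \ref{thm:lip} and
\ref{thm:measure} are needed.

\begin{example}
  On $(\R/2\pi\mathbb Z)^3$, consider $h=dx^2+e^{2a(x)}dy^2+e^{-2a(x)}dz^2$.
  This metric has the Euclidean volume form, and its curvature operator
  has eigenvalues $\pm a''-(a')^2$ and $(a')^2$. Thus $R=-2(a')^2$.

  \emph{Sharpness.} For $a=\delta\sin jx$, the quantities
  $\|h-g_{\rm flat}\|_{C^0}$, $\Tot(h)$ and $|\int R\,dv|$ are of order
  $\delta$, $\delta j^2$ and $\delta^2j^2$, respectively. So Theorem
  \ref{thm:lip} is sharp up to its constant.

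  \emph{Scalar curvature bounds.} Taking $\delta=1/j$, we obtain metrics
  with uniformly bounded scalar curvature that converge to the flat
  metric, while $\int R\,dv$ is a nonzero constant.

  \emph{Exponents below one.} Let $a$ be a sawtooth with $j$ teeth and
  slopes $\pm1$, rounded off on very short intervals. For any given
  $q<1$, we can keep $\int|\Rm|^q\,dv$ bounded as $j\to\infty$, while
  $\int R\,dv\to-2(2\pi)^3$.
\end{example}

\begin{example}
  Let $v\ge1$ be a nonconstant smooth function on $\R^n$ that equals $1$
  outside the unit ball. The metric $v^{4/(n-2)}g_{\rm flat}$ has total
  scalar curvature $\frac{4(n-1)}{n-2}\int|\nabla v|^2>0$. Insert $j^n$
  copies of it, scaled to radius $j^{-n/(n-2)}$, at the points of a grid
  of mesh $1/j$ in the unit flat torus. For large $j$, neither $\Tot$ nor
  $\int R\,dv$ depends on $j$. The resulting metrics are uniformly
  bi-Lipschitz to the flat one and converge to it in measure, and their
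  distance functions converge uniformly. Nevertheless, their scalar
  curvature measures do not tend to zero.
\end{example}

\end{document}
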